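\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\def\RR{{\bf R}}
\def\CC{{\bf C}}
\def\HH{{\bf H}}
\def\QC{{\cal QC}}
\def\F{{\cal F}}
\def\T{{\cal T}}
\def\P{{\cal P}}
\def\ER{E_{\RR}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ax}{ax}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ad}{Ad}
\newtheorem{thmI}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newenvironment{proof}[1][Proof]{\noindent{\sc #1.}}{$\;\square$\vskip .15in}

\begin{document}
\title{Pleating invariants for finitely generated Kleinian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a non-Fuchsian, finitely generated, torsion free Kleinian group is determined in its quasiconformal deformation space by its pleating invariants. Keen and Series proved this for quasifuchsian punctured torus groups. We allow arbitrary bending laminations, cusps, compressible boundary and degenerate ends.

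The result follows from a strict inequality between the lengths of the bending laminations of two groups, measured on each other's convex core boundaries. The same inequality shows that either the bending measure or the metric on the boundary determines the group, in the same generality. We also prove that lengths are global analytic coordinates on pleating varieties. For quasifuchsian groups of any finite type, we decide exactly when the image of a pleating plane is the whole region under Kerckhoff's line of minima.
\end{abstract}

\section{Introduction}

In \cite{KS}, Keen and Series classified the non-Fuchsian quasifuchsian punctured torus groups by their {\em pleating invariants}: the projective classes of the two bending measures of the convex core, and their lengths. Their proof uses the special nature of laminations on the punctured torus. In this paper we extend their theorem to all finitely generated torsion free Kleinian groups.

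Let $G$ be such a group, non-elementary and with non-empty regular set $\Omega$. The surface $S=\Omega/G$ is of finite type and may be disconnected. Let $\T$ be its Teichm\"uller space and $ML$ its space of compactly supported measured laminations. We write $l_\mu(z)$ for the length of $\mu\in ML$ at $z\in\T$. Let $\QC$ be the space of quasiconformal deformations of $G$, marked up to isotopy. Let $\F\subset\QC$ be the set of {\em Fuchsian} points, those whose limit set lies in a circle.

For $q\in\QC$, the boundary of the convex core $C(q)$ of the quotient manifold $M(q)$ is a pleated surface marked by $S$. It has a hyperbolic metric $m(q)\in\T$ and a bending measure $\beta(q)\in ML$. We say that $q$ and $q'$ have {\em the same pleating invariants} on a component of $S$ if, on that component, $\beta(q')=k\beta(q)$ for some $k>0$, and $\beta(q)$ has the same length in $m(q)$ as in $m(q')$.

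\begin{thmI}\label{I:inv}
A point of $\QC-\F$ is determined by its pleating invariants. More generally, let $q\in\QC-\F$ and $q'\in\QC$. Suppose that on each component of $S$ they have the same pleating invariants, or the same bending measure, or the same metric. Then $q=q'$.
\end{thmI}

By the ending lamination theorem \cite{BCM,Bow}, $\QC$ consists of all the groups with the same marked topological type, cusps and ending laminations as $G$. Thus these data, together with the pleating invariants, classify the non-Fuchsian groups. Theorem~\ref{I:inv} is a consequence of the following {\em monotonicity theorem}.

\begin{thmI}\label{I:mon}
Let $q\ne q'$ be points of $\QC$, not both Fuchsian, with metrics $m,m'$ and bending measures $\beta,\beta'$. Then
$$l_\beta(m')+l_{\beta'}(m)>l_\beta(m)+l_{\beta'}(m').$$
\end{thmI}

The laminations $\beta$ and $\beta'$ are allowed to intersect. In the course of the proof we obtain

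\begin{thmI}\label{I:homeo}
The map $m:\QC\to\T$ is a homeomorphism, and a $C^1$ diffeomorphism off $\F$. The map $\beta:\QC-\F\to ML$ is a homeomorphism onto an open set.
\end{thmI}

Now let $\mu_1,\dots,\mu_k\in ML$ be linearly independent transverse measures on a single geodesic lamination. Their {\em pleating variety} $\P$ is the set of $q\in\QC-\F$ such that $\beta(q)=\sum a_i\mu_i$ with all $a_i>0$. On $\P$ we write $l_{\mu_i}$ for $l_{\mu_i}(m(q))$.

\begin{thmI}\label{I:var}
If $\P$ is non-empty, it is a real analytic submanifold of $\QC$ of dimension $k$. Each of $(a_1,\dots,a_k)$ and $(l_{\mu_1},\dots,l_{\mu_k})$ is an analytic diffeomorphism from $\P$ onto an open subset of $\RR^k$.
\end{thmI}

Suppose in particular that $\QC$ is the quasifuchsian space of a surface $\Sigma$ of finite type, and that $\mu,\nu\in ML(\Sigma)$ fill up $\Sigma$. Placing $\mu$ on one side of the core and $\nu$ on the other, we get the {\em pleating plane} $\P_{\mu,\nu}$. Set
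$$f_{\mu,\nu}(x)=\min\{l_\nu(X): X\in{\rm Teich}(\Sigma),\ l_\mu(X)\le x\}.$$
The graph of $f_{\mu,\nu}$ is the image under $(l_\mu,l_\nu)$ of Kerckhoff's line of minima \cite{KerLM}. Call a measured lamination {\em even} if it has no closed leaves, or if it is a union of closed leaves of equal weight.

\begin{thmI}\label{I:plane}
The map $(l_\mu,l_\nu)$ is an analytic diffeomorphism from $\P_{\mu,\nu}$ onto an open subset of
$$R_{\mu,\nu}=\{(x,y): x>0,\ 0<y<f_{\mu,\nu}(x)\}.$$
Its image is all of $R_{\mu,\nu}$ if and only if both $\mu$ and $\nu$ are even.
\end{thmI}

On the punctured torus every lamination is even, and we recover the parametrization in Theorem~2 of \cite{KS}. We do not determine the image of the length map for the general varieties of Theorem~\ref{I:var}.

\medskip
The closest earlier results are as follows. Choi and Series \cite{CS} proved that lengths are coordinates when $G$ is geometrically finite and the bending locus consists of closed curves. That the bending measure determines the group was proved by Bonahon and Otal \cite{BO} for closed curves, by Series \cite{SerT} for the punctured torus, and by Dular and Schlenker \cite{DS1} for convex cocompact groups. Dular extended this to geometrically finite groups \cite{Du2} and to singly degenerate surface groups \cite{Du1}. Very recently Dular and Schlenker \cite{DS2} proved the statement about $m$ in Theorem~\ref{I:homeo} for convex cocompact groups. To our knowledge, Theorem~\ref{I:mon} is new even for convex cocompact groups, and so are Theorems~\ref{I:inv}, \ref{I:var} and \ref{I:plane} for irrational laminations in higher genus. Theorem~\ref{I:homeo} is new for $m$ when there are cusps or degenerate ends, and for $\beta$ for general geometrically infinite groups.

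The proof has a local and a global part. The local part says that a certain quadratic form $h$ on the tangent space to $\QC-\F$ is positive definite. We estimate $h$ from below, uniformly, at groups bent along closed curves. The estimate is an integration by parts in the formalism of Hodgson and Kerckhoff \cite{HK}, with the normalization of Schlenker \cite{Sch}. It is closely related to the one which Dular and Schlenker \cite{DS2} use on compact domains with smooth boundary. We work on the core itself, which has edges and may have infinite volume, and our estimate has no negative error term. The global part is a mountain pass argument which rests on the convexity of lengths in shear coordinates. Theorems~\ref{I:inv}--\ref{I:var} do not use the uniqueness results just quoted.

Sections~\ref{s:back} and \ref{s:len} contain background on convex cores and length functions. The estimate is in section~\ref{s:rat}, and the positivity of $h$ in section~\ref{s:loc}. In section~\ref{s:glob} we prove Theorems~\ref{I:inv}--\ref{I:homeo} and an inequality for volumes. Theorems~\ref{I:var} and \ref{I:plane} are proved in section~\ref{s:planes}. A technical lemma about the ends of the core is proved in the appendix.

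\section{Background}\label{s:back}

\subsection{The convex core}\label{s:core}

Let $d=\dim_\CC\T$; we may suppose $d\ge1$. The conformal structure at infinity gives the Ahlfors--Bers biholomorphism $c:\QC\to\T$. If $q\notin\F$, the closed leaves of $\beta(q)$ have weight less than $\pi$. If $q\in\F$, the core is a surface, and $\partial C$ means its two sides, joined along its boundary curves with bending angle $\pi$. In all cases $c(q)$ is the grafting of $m(q)$ along $\beta(q)$, so the pair $(m(q),\beta(q))$ determines $q$. We call $q$ {\em rational} if $q\notin\F$ and $\beta(q)$ is supported on closed geodesics.

\begin{thm}[Bridgeman--Canary \cite{BC}]\label{t:BC}
There is a function $k(\epsilon)$ with the following property. Suppose that, for one of the hyperbolic structures $c(q)$ and $m(q)$, every closed geodesic in $S$ which is null homotopic in $M(q)$ has length at least $\epsilon$. Then the Teichm\"uller distance from $c(q)$ to $m(q)$ is at most $k(\epsilon)$.
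\end{thm}

In particular, $m$ is proper.

For an orientation reversing involution $\iota$ of $S$, let $Z_\iota\subset\T$ be its fixed set. This is a closed submanifold of real codimension $d$. The $Z_\iota$ form a locally finite family, whose union we call $Z$. Let $\beta_\iota$ be the union of the closed curves fixed by $\iota$, with weight $\pi$.

\begin{lemma}\label{l:F}
If $q\in\F$, then for some $\iota$ we have $c(q),m(q)\in Z_\iota$ and $\beta(q)=\beta_\iota$. The map $m$ is finite to one on $\F$. No point of $\QC-\F$ has the same bending measure as a point of $\F$.
\end{lemma}

\begin{proof}
Take the involution induced by reflection in the circle containing the limit set. The second statement follows because only finitely many $\iota$ fix a given point of $\T$. For the last, either $\beta(q)$ has a leaf of weight $\pi$, or it is zero. In the latter case all the limit sets in $\QC$ are Jordan curves, and those with no bending are round.
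\end{proof}

We shall often assume that $d\ge3$, which is justified as follows. By residual finiteness, $G$ has a subgroup $\hat G$ of some finite index $j\ge3$. Since $2d$ equals $3|\chi(S)|$ minus the number of punctures, the dimension for $\hat G$ is at least $jd$. The space $\QC$ embeds holomorphically in the deformation space of $\hat G$. Limit sets are unchanged, $m$ and $\beta$ lift, and lengths of laminations are multiplied by $j$.

\subsection{Infinitesimal deformations}

Identify a Killing field on $\HH^3$ with $X+iY$, where $X$ is its value and $Y$ is half its curl at a given point. This identifies the flat $\mathfrak{sl}_2(\CC)$-bundle over $M=M(q)$ with $E=TM\otimes\CC$, with connection
$$D_e s=\nabla_e s+i\,s\times e .$$
The complex bilinear extension $\langle\ ,\ \rangle$ of the metric is flat. A non-zero vector $v\in T_q\QC$ determines a non-zero class in $H^1(M;E)$. If a closed $E$-valued $1$-form represents this class, we say that it represents $v$.

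Regard an $E$-valued $1$-form $\omega$ as a field of complex $3\times3$ matrices. Its skew part is $e\mapsto(\ax\omega)\times e$ for a vector $\ax\omega$. We have
\begin{equation}\label{e:ax}
\ax Ds=\tfrac12\curl s+is,\qquad \tr Ds=\dv s.
\end{equation}
A closed form is locally exact, so
\begin{equation}\label{e:div}
\dv\ax\omega=i\tr\omega\qquad\mbox{if $\omega$ is closed.}
\end{equation}
For closed $\omega$ we also have $(d^\nabla\omega)(e,e')=i\,\omega(e)\times e'-i\,\omega(e')\times e$. Substituting this and its conjugate in $d\langle\omega\wedge\bar\omega\rangle$ gives $-2i(\tr(\omega\bar\omega)-|\tr\omega|^2)\,d{\rm vol}$. Equivalently,
\begin{equation}\label{e:stokes}
d\langle\Re\omega\wedge\Im\omega\rangle=\bigl(|\omega|^2-4|\ax\omega|^2-|\tr\omega|^2\bigr)\,d{\rm vol}.
\end{equation}

Along a totally geodesic surface there is a flat splitting $E=\ER\oplus i\ER$. Here $\ER$ consists of the vectors $X+iY$ with $X$ tangent and $Y$ normal. Thus in $i\ER$ the real part is normal and the imaginary part is tangent.

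Orient $S$ as the boundary of $C$, with outward normal $n$. Given $m\in\T$, regard $(S,m)$ as a totally geodesic surface in a Fuchsian manifold, and let $E_0$ be the resulting flat bundle over $S$. A tangent vector to $\T$ at $m$ is given uniquely by a variation $2m(A\cdot,\cdot)$ of the metric, where $A:TS\to TS$ is symmetric, traceless, square integrable and satisfies $d^\nabla A=0$. Then $A$ is a closed $\ER$-valued form which represents the variation of the holonomy. The form
$$\{A,A'\}=\int_S\langle A\wedge A'\rangle$$
is a constant multiple of the Weil--Petersson symplectic form.

\subsection{Shear-bend coordinates}

We recall some results of Bonahon \cite{BonS,BonV}. Let $\lambda$ be maximal among compact geodesic laminations on $S$. The shear coordinates $\sigma_\lambda$ map $\T$ analytically onto an open convex cone in the space of real transverse cocycles for $\lambda$. Bending the surface $(S,m)$ by a cocycle $b$ gives a representation of the fundamental group of each component. With the appropriate sign for the shear, $\sigma_\lambda(m)+ib$ is a local holomorphic coordinate for such representations, taken with peripheral elements parabolic.

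So if $\lambda$ contains the support of $\beta(q)$, we get a holomorphic map $\Gamma_\lambda$ defined near $q$. It satisfies
$$\Gamma_\lambda(q')=\sigma_\lambda(m(q'))+i\beta(q')$$
whenever $\lambda$ also contains the support of $\beta(q')$. For a cocycle $\alpha$ put $t_\alpha=d\sigma_\lambda^{-1}(\alpha)$. If $\alpha\in ML$, this is the infinitesimal earthquake along $\alpha$.

Tangent vectors to $ML$ are transverse cocycles, and difference quotients converge to them as transverse H\"older distributions \cite{BonH}. The next result holds for all finitely generated groups.

\begin{thm}[{\cite[Theorems 1, 2 and Proposition 5]{BonV}}]\label{t:Bon}
The map $m$ is $C^1$, and $\beta$ is continuous and has a tangent map everywhere. Let $\dot\beta$ be the image of $v\in T_q\QC$ under this tangent map. If $\lambda$ contains the supports of $\beta(q)$ and $\dot\beta$, then
$$d\Gamma_\lambda(v)=d\sigma_\lambda(dm(v))+i\dot\beta.$$
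\end{thm}

Let $B(A)\in H^1(S;E)$ be the variation of the boundary holonomy when $m$ moves in the direction $A$ and $\beta(q)$ is held fixed. In the shear-bend coordinates of any $\lambda$ containing the support of $\beta(q)$, the map $B$ is $d\sigma_\lambda$. The restriction of $v$ to $S$ can therefore be written uniquely as
\begin{equation}\label{e:split}
v|_S=B(A_1(v))+iB(A_2(v)),
\end{equation}
and Theorem~\ref{t:Bon} says that $A_1(v)=dm(v)$ and $A_2(v)=t_{\dot\beta}$. Applying this to $iv$ gives $A_2(v)=-dm(iv)$. We define
$$h(v,w)=\{A_1(v),A_2(w)\}.$$
Since $m$ is $C^1$, this is a continuous real bilinear form on $T\QC$.

\section{Length functions}\label{s:len}

The functions $l_\mu$ are analytic, and together with their derivatives they depend continuously on $\mu$ \cite{KerEA}. For each $z\in\T$ the map $\mu\mapsto dl_\mu(z)$ is injective \cite{KerLM,Th}. Also $\inf_\T l_\mu=0$, as one sees by following the Teichm\"uller ray which contracts $\mu$.

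In our normalization, Wolpert's duality formula \cite{Wo} reads
\begin{equation}\label{e:dual}
dl_\mu=-\{\,\cdot\,,t_\mu\}.
\end{equation}
Since the sign matters, we check it. Let $\gamma$ be a simple closed geodesic with unit tangent $e$, and put $y=n\times e$. Let $K$ be the flat section near $\gamma$ which equals $e$ on $\gamma$. Let $\chi$ increase from $0$ to $1$ across $\gamma$ in the direction $y$. Increasing the bending along $\gamma$ turns $y$ towards $-n$, which is the motion given by the Killing field $-iK$. So $t_\gamma$ is represented by $-K\,d\chi$, and
$$\{A,t_\gamma\}=-\int_\gamma\langle Ae,e\rangle=-dl_\gamma(A).$$
The general case follows by continuity.

\begin{lemma}\label{l:convex}
The length of any closed geodesic or measured lamination is a convex function of $\sigma_\lambda$. It is linear for a lamination supported in $\lambda$.
\end{lemma}

\begin{proof}
Linearity is in \cite{BonS}. Convexity is due to Bestvina, Bromberg, Fujiwara and Souto \cite{BBFS} for finite $\lambda$ and to Th\'eret \cite{The} in general. Here is an argument which allows cusps. It suffices to treat a closed geodesic $\gamma$ which is not a leaf of $\lambda$.

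By the construction in \cite{BonS}, the holonomy of $\gamma$ after shearing by a small cocycle $\alpha$ is a limit of products
\begin{equation}\label{e:prod}
T_{g_1}^{x_1}\cdots T_{g_r}^{x_r}\gamma .
\end{equation}
Here $g_1,\dots,g_r$ are leaves which cross a fundamental segment of the axis in order, $T_g^x$ is translation by $x$ along $g$, and the $x_j$ are linear in $\alpha$. The endpoints of $g_1,\dots,g_r,\gamma g_1$ bound nested intervals. Using them as bases of $\RR^2$, we conjugate (\ref{e:prod}) to a product of the matrices ${\rm diag}(e^{x_j/2},e^{-x_j/2})$ and fixed non-negative matrices. So the logarithm of the trace of each power of (\ref{e:prod}) is convex in $\alpha$. Hence so is the translation length.
\end{proof}

Differentiating the same product expansion gives the cosine formula
$$dl_\gamma(t_\alpha)=\pm\int_\gamma\cos\theta\,d\alpha .$$
Here $\theta$ is the angle between $\gamma$ and the leaves, $\alpha$ is viewed as a H\"older distribution, and the sign is universal. We use it to differentiate $dl_\beta$ with respect to $\beta$; for closed surfaces compare \cite{KrS}.

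\begin{lemma}\label{l:der}
Fix $q\in\QC$ and put $\beta=\beta(q)$. The field of covectors
$$q'\mapsto(dl_{\beta(q')}-dl_\beta)(m(q'))$$
is differentiable at $q$, with derivative $v\mapsto-\{\,\cdot\,,A_2(v)\}$.
\end{lemma}

\begin{proof}
In a chart, let $(q_j-q)/\epsilon_j\to v$ with $\epsilon_j\downarrow0$, and put $\beta_j=\beta(q_j)$. Then $(\beta_j-\beta)/\epsilon_j\to\dot\beta$ as H\"older distributions. Let $\gamma$ be a non-simple closed geodesic. Simple geodesics cross $\gamma$ at angles bounded away from zero, so we may pass to the limit in the cosine formula. The differentials of the lengths of such geodesics span the cotangent space. Hence, at $m(q)$,
$$(t_{\beta_j}-t_\beta)/\epsilon_j\to t_{\dot\beta}=A_2(v).$$
By (\ref{e:dual}), $(dl_{\beta_j}-dl_\beta)/\epsilon_j\to-\{\,\cdot\,,A_2(v)\}$ at $m(q)$. Evaluating at $m(q_j)$ instead does not change the limit, because $l_{\beta_j}\to l_\beta$ in $C^2$ and $m(q_j)-m(q)=O(\epsilon_j)$.
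\end{proof}

\section{Rational bending}\label{s:rat}

In this section $q$ is rational. The boundary of $C=C(q)$ consists of totally geodesic {\em faces}, which meet along finitely many closed geodesic {\em edges} $\gamma$ with bending angles $\theta_\gamma\in(0,\pi)$.

\begin{thm}\label{t:rat}
If $q$ is rational, then $h$ is symmetric on $T_q\QC$. Moreover, every $v\in T_q\QC$ is represented on $C$ by a closed form $\omega$ with
$$\int_C|\omega|^2\le h(v,v).$$
\end{thm}

Fix $v$ and write $A=A_1+iA_2$, where $A_j=A_j(v)$. We shall prescribe the boundary values of a representative of $v$, and then make it symmetric without changing the integral of (\ref{e:stokes}).

\subsection{Boundary values}

The bundle $E|_{\partial C}$ is obtained from $E_0$ by cutting along each edge $\gamma$ and regluing by a rotation about $\gamma$. Near $\gamma$ we have a flat splitting $E_0=\CC K\oplus K^\perp$. The holonomy of $K^\perp$ has eigenvalues $e^{\pm l_\gamma}\neq1$, so the $K^\perp$-component of $A_j$ is exact near $\gamma$. Write it as $Du_j$, where $u_j$ is a section of $K^\perp\cap\ER$. Cut off $u_j$ away from the edges, and put $u=u_1+iu_2$.

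Near the edges, $A_j-Du_j$ takes values in $\CC K$. It thus describes a deformation of the Fuchsian flat connection which commutes with the regluing. So it defines an $E$-valued form on $\partial C$ which represents $B(A_j)$. By (\ref{e:split}), the form
$$\eta=A-Du$$
represents $v|_S$. The following lemma is proved in the appendix.

\begin{lemma}\label{l:ext}
There is a smooth closed form $\omega_0\in L^2(C)$ which represents $v$ and restricts to $\eta$ on $\partial C$.
\end{lemma}

Stokes' theorem applies to products of closed $L^2$ forms on $C$, as one sees by using cutoff functions with bounded gradient. Let $\omega_0',\eta',A'$ be the forms associated to a second vector $w$. Since $\langle\omega_0\wedge\omega_0'\rangle$ is closed,
$$0=\int_{\partial C}\langle\eta\wedge\eta'\rangle=\int_S\langle A\wedge A'\rangle.$$
The imaginary part of this equation is $h(v,w)-h(w,v)=0$. This proves the symmetry.

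On an edge $\gamma$, write $u_1=fy+ign$ with $f,g$ real functions of arc length. Then
$$D_eu_1=(f'-g)y+i(g'-f)n,$$
and this equals $\langle A_1e,y\rangle y$. Hence
\begin{equation}\label{e:ode}
\langle A_1e,y\rangle=g''-g.
\end{equation}
Let $F^+$ be the face into which $y$ points and $F^-$ the face on the other side. In $M$, the vectors $y,n$ have two values along $\gamma$, one for each face. With $\theta=\theta_\gamma$ and $y_0,n_0$ the bisectors, these are
$$y^\pm=\cos\tfrac\theta2\,y_0\mp\sin\tfrac\theta2\,n_0,\qquad n^\pm=\cos\tfrac\theta2\,n_0\pm\sin\tfrac\theta2\,y_0 .$$
Along $\gamma$ define
$$s_0=(fy_0+ign_0)/\cos\tfrac\theta2 .$$
Then $s_0-u\in i\ER$ for both faces. Extend $s_0$ to a smooth compactly supported section over $C$ such that $s_0-u\in i\ER$ on every face. Put $\omega_1=\omega_0+Ds_0$.

\subsection{The integration by parts}

For $\omega\in L^2(C)$ set
$$Q(\omega)=\int_C|\omega|^2-4|\ax\omega|^2-|\tr\omega|^2.$$
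Let $\cal H$ be the space of sections $s\in H^1(C;E)$ whose boundary values lie in $i\ER$ on every face.

\begin{lemma}\label{l:Q}
For all $s\in\cal H$ we have $Q(Ds)=0$ and
$$Q(\omega_1+Ds)=h(v,v)-\sum_\gamma2\tan\frac{\theta_\gamma}2\int_\gamma(g'^2+g^2).$$
\end{lemma}

\begin{proof}
The smooth elements of $\cal H$ with compact support disjoint from the edges are dense in $\cal H$. To see this, cut off at infinity, truncate $|s|$, use logarithmic cutoffs around the edges (which have codimension two), and smooth. As $Q$ is continuous on $L^2$, we may assume that $s$ is of this kind.

Put $\omega=\omega_1+Ds$. On a face $F$, it restricts to $A+D\tau$, where $\tau=s_0+s-u$ lies in $i\ER$. Write $\tau=\phi n+iY$ with $Y$ tangent, and let $J=n\times{}$. The real part of $D\tau$ is normal, and its imaginary part is the tangential form $\nabla Y+\phi J$. Thus on $F$,
$$\langle\Re\omega\wedge\Im\omega\rangle=\langle A_1\wedge A_2\rangle+\langle A_1\wedge\nabla Y\rangle+\phi\langle A_1\wedge J\rangle .$$
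The last term vanishes because $\tr A_1=0$. The middle term is $-d\langle A_1,Y\rangle$ because $d^\nabla A_1=0$. By (\ref{e:stokes}) and Stokes' theorem,
$$Q(\omega)=h(v,v)-\sum_\gamma\int_\gamma\langle A_1e,Y^+-Y^-\rangle,$$
where $Y^\pm$ are the values of $Y$ from $F^\pm$, viewed as tangent vectors to $S$.

Along $\gamma$ the section $u$ has the same components in the two frames $e,y^\pm,n^\pm$. So the $e$-component of $Y^+-Y^-$ is zero, and its $y$-component is
$$\langle\Im s_0,y^+-y^-\rangle=-2g\tan(\theta_\gamma/2).$$
By (\ref{e:ode}), the edge $\gamma$ contributes $2\tan(\theta_\gamma/2)\int_\gamma(g''-g)g$. Integration by parts gives the stated formula. The same computation with $\omega_1$, $A$, $u$ and $s_0$ replaced by zero gives $Q(Ds)=0$.
\end{proof}

\subsection{The normalization}

\begin{lemma}\label{l:gauge}
There exists $s\in\cal H$ such that $\ax(\omega_1+Ds)=0$.
\end{lemma}

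\begin{proof}
Write $\ax\omega_1=b+ib'$. By (\ref{e:div}), the fields $b,b'$ and their divergences are in $L^2$. On a face, the tangential block of $\Re\omega_1$ is the symmetric tensor $A_1$, so $b$ is tangent to the face.

Let $H_0(\curl)$ be the closure of the smooth real vector fields with compact support in the interior of $C$, for the norm given by $\|X\|^2+\|\curl X\|^2$. By the Riesz representation theorem there is $X\in H_0(\curl)$ with
$$\int_C\langle\tfrac12\curl X+b,\tfrac12\curl X'\rangle+\langle X+b',X'\rangle=0\qquad\mbox{for all }X'\in H_0(\curl).$$
Put $Y=\frac12\curl X+b$ and $s=X+iY$. The equation says that $\frac12\curl Y+X+b'=0$. By (\ref{e:ax}), $\ax(\omega_1+Ds)=0$.

It remains to show that $s\in\cal H$. We have $\dv X=-\dv b'$ and $\dv Y=\dv b$, so $s$, $\curl s$ and $\dv s$ are in $L^2$. In the weak sense $X$ is normal to the boundary. Also $Y$ is weakly tangent to it, since $b$ is tangent and $\curl X$ is orthogonal to all gradients of test functions on $C$.

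On a bounded convex Euclidean domain, an $L^2$ field with curl and divergence in $L^2$, which is weakly normal or weakly tangent to the boundary, lies in $H^1$ \cite[Theorem 2.17]{ABDG}. In suitable upper half space coordinates, $C$ is locally a Euclidean half space or convex wedge. The hypotheses are preserved by cutting off and by conformal changes of metric. Hence $s$ is locally in $H^1$ up to the boundary, with boundary values in $i\ER$.

Finally take compactly supported cutoffs $\chi_j\to1$ with $|d\chi_j|\le1$. Then $\chi_js\in\cal H$, so $Q(D(\chi_js))=0$. That is,
$$\|D(\chi_js)\|^2=4\|\ax D(\chi_js)\|^2+\|\dv(\chi_js)\|^2.$$
The right side is bounded by (\ref{e:ax}). Therefore $s\in H^1(C;E)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:rat}]
Symmetry was shown above. Let $\omega=\omega_1+Ds$, with $s$ as in Lemma~\ref{l:gauge}. Then $\tr\omega=0$ by (\ref{e:div}). So $\int_C|\omega|^2=Q(\omega)$, which is at most $h(v,v)$ by Lemma~\ref{l:Q}.
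\end{proof}

\section{The local monotonicity theorem}\label{s:loc}

\begin{thm}\label{t:loc}
The form $h$ is symmetric and positive definite at every point of $\QC-\F$. On $\QC-\F$ the map $m$ is a local $C^1$ diffeomorphism, the map $\beta$ is open, and the rational points are dense.
\end{thm}

Let $U\subset\QC-\F$ be the open set on which $dm$ is invertible. We show that it is non-empty and closed in $\QC-\F$.

\begin{lemma}\label{l:nonempty}
The set $U$ is non-empty.
\end{lemma}

\begin{proof}
Let $\beta_0$ be the bending measure of any point of $\QC-\F$. If an essential simple closed curve $\gamma\subset S$ is null homotopic in $M$, then $i(\gamma,\beta_0)\ge2\pi$. Indeed, its geodesic representative on $\partial C$ lifts to a closed curve in $\HH^3$ of total curvature at most $i(\gamma,\beta_0)$; see \cite{BO,Lec}.

Let $r=k(1)+1$, with $k$ as in Theorem~\ref{t:BC}. Choose $z\in\T$ with $l_{\beta_0}(z)<e^{-2r}$. Then $l_{\beta_0}<1$ on the Teichm\"uller ball of radius $r$ about $z$. A primitive closed geodesic of length less than $1$ is simple and has a collar of width greater than $1$. Its intersection number with $\beta_0$ is therefore less than $1$, at any point of this ball. So neither it nor, as $G$ is torsion free, any of its powers is null homotopic in $M$.

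By Theorem~\ref{t:BC}, the map $m\circ c^{-1}$ moves the points of the ball a distance at most $r-1$. Homotoping it to the identity along Teichm\"uller geodesics, we see by degree that its image contains a neighborhood of $z$. Since $m(\F)\subset Z$ has measure zero, Sard's theorem gives a point of $U$.
\end{proof}

\begin{lemma}\label{l:open}
The map $\beta$ is open on $U$. In particular, the rational points are dense in $U$.
\end{lemma}

\begin{proof}
Let $q\in U$, and use $z=m(q')$ as a coordinate near $q$. The continuous field $(dl_{\beta(q')}-dl_{\beta(q)})(z)$ vanishes at $q$. By Lemma~\ref{l:der} it has invertible derivative there, since $A_2(v)=-dm(iv)$. So it has non-zero degree on small spheres about $q$. For $\mu$ near $\beta(q)$, the field $(dl_{\beta(q')}-dl_\mu)(z)$ is a small perturbation of it, and so vanishes at some $q'$ near $q$. Then $\beta(q')=\mu$.
\end{proof}

\begin{lemma}\label{l:closed}
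If $q\in\QC-\F$ is a limit of rational points, then $h$ is symmetric and positive definite at $q$, and $q\in U$.
\end{lemma}

\begin{proof}
Let $q_j\to q$ be rational. Symmetry passes to the limit. Suppose $h(v,v)\le0$ for some $v\in T_q\QC$, and choose $v_j\in T_{q_j}\QC$ tending to $v$. By Theorem~\ref{t:rat}, $v_j$ is represented by a form $\omega_j$ whose $L^2$ norm on $C(q_j)$ tends to zero.

Choose holonomy representations $\rho_j\to\rho$, and cocycles $\zeta_j\to\zeta$ representing $v_j$ and $v$. On the convex hull of the limit set of $q_j$ we can write $\omega_j=ds_j$, where $s_j$ takes values in $\mathfrak{sl}_2(\CC)$ and
$$s_j(\rho_j(g)x)=\Ad\rho_j(g)\,s_j(x)+\zeta_j(g).$$
The hull for $q$ has non-empty interior. In this interior choose a relatively compact convex open set $V$ which contains a closed ball and its images under a finite generating set of $\rho(G)$. The limit sets converge, and $M(q_j)$ is bilipschitz to $M(q)$ with constant tending to $1$. So for large $j$, the set $V$ lies in the hull for $q_j$ and projects to $M(q_j)$ with bounded multiplicity.

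Thus $ds_j\to0$ in $L^2(V)$. By the Poincar\'e inequality, $s_j-k_j\to0$ in $L^2(V)$ for some constants $k_j$. Hence $\zeta_j(g)-k_j+\Ad\rho_j(g)k_j\to0$ for each generator $g$. Since $\rho(G)$ is non-elementary, the $k_j$ are bounded, and $\zeta$ is a coboundary. So $v=0$.

This proves positivity. As $h(v,v)=\{dm(v),A_2(v)\}$, the map $dm$ is injective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:loc}]
Suppose first that $d\ge3$, so that $\QC-\F$ is connected by Lemma~\ref{l:F}. By Lemmas~\ref{l:open} and \ref{l:closed}, $U$ is the closure in $\QC-\F$ of the set of rational points. It is open and non-empty, so it is all of $\QC-\F$, and Lemma~\ref{l:closed} gives the statement about $h$. That statement descends from a subgroup of finite index, so it holds for all $d$. It implies $U=\QC-\F$, and Lemma~\ref{l:open} gives the rest.
\end{proof}

\section{The monotonicity theorem}\label{s:glob}

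\subsection{The metric as a coordinate}

\begin{prop}\label{p:m}
The map $m:\QC\to\T$ is a homeomorphism.
\end{prop}

\begin{proof}
Suppose $d\ge3$, so that $\T-Z$ is simply connected. By Theorem~\ref{t:loc} and Lemma~\ref{l:F}, the set $m^{-1}(\T-Z)$ is obtained from $\QC-\F$ by removing a locally finite union of submanifolds of codimension $d$. So it is connected and dense. On it $m$ is a proper local diffeomorphism, hence a covering of $\T-Z$, hence a diffeomorphism.

Let $z\in\T$, and let $B_j$ be balls shrinking to $z$. The fibre $m^{-1}(z)$ is the nested intersection of the closures of the connected sets $m^{-1}(B_j-Z)$. These closures are compact, so the fibre is non-empty and connected. It has finitely many points in $\F$, and its other points are isolated. It is therefore a single point. Being a proper continuous bijection, $m$ is a homeomorphism.

For general $d$, injectivity follows by passing to a subgroup. Properness and invariance of domain complete the proof.
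\end{proof}

Write $\beta_z=\beta(m^{-1}(z))$, and define a continuous $1$-form on $\T$ by $\vartheta(z)=dl_{\beta_z}(z)$. Off $m(\F)$, we use $dm$ to regard $h$ as a form on $T\T$.

\begin{lemma}\label{l:W}
There is a $C^1$ function $W$ on $\T$ with $dW=-\vartheta$. For $z\notin m(\F)$, the function $W+l_{\beta_z}$ has a strict local minimum at $z$.
\end{lemma}

\begin{proof}
Let $z\notin m(\F)$. By Lemma~\ref{l:der}, the form $dl_{\beta_z}-\vartheta$ vanishes at $z$ and has derivative $h$ there. Since $h$ is symmetric, $\vartheta$ is differentiable with symmetric derivative off $m(\F)$, and so is closed there. If $d\ge3$, it is exact on $\T-Z$. Any loop can be perturbed off $Z$, so by continuity $\vartheta$ is exact on $\T$. For general $d$, pull back the primitive from a subgroup and divide by the index. The second statement holds because $h$ is positive definite.
\end{proof}

\subsection{From local to global}

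\begin{prop}\label{p:min}
For every $z\in\T$, the function $W+l_{\beta_z}$ attains its global minimum at $z$. If $z\notin m(\F)$, it does so nowhere else.
\end{prop}

\begin{proof}
We may assume that $d\ge3$. By continuity it is enough to treat $z\notin m(\F)$. Put $\beta=\beta_z$, and fix $z'\ne z$. We shall modify $W+l_\beta$ to a proper function all of whose critical points are local minima.

Choose a pants decomposition of $S$. For each pants curve, add a simple closed curve which crosses it and misses the other pants curves, together with its image under the Dehn twist. The resulting curves $\gamma_1,\dots,\gamma_r$ fill up $S$. Their length differentials span every cotangent space, because lengths are strictly convex along twists. For $a=(a_j)$ with all $a_j>0$, the function $N=\sum a_jl_{\gamma_j}$ is proper on $\T$.

For each involution $\iota$, consider the pairs $(x,b)\in Z_\iota\times\RR^r$ such that
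$$\sum b_j\,dl_{\gamma_j}(x)=dl_{\beta_\iota}(x)-dl_\beta(x).$$
They form a manifold of dimension $d+(r-2d)=r-d$. So the multiples of the vectors $b$ which occur form a set of measure zero in $\RR^r$. Choose $a$ outside the countable union of these sets.

Take $R>\max(N(z),N(z'))$. Let $\phi:(-\infty,R+1)\to[0,\infty)$ be smooth and convex, zero on $(-\infty,R]$, and tending to infinity at $R+1$. On $V=\{N<R+1\}$ define
$$\Psi=W+l_\beta+\phi\circ N .$$
By Lemma~\ref{l:convex}, $V$ is a bounded open convex set in shear coordinates, and so is diffeomorphic to $\RR^{2d}$. The function $\Psi$ is $C^1$ and tends to infinity at the boundary of $V$.

Let $x$ be a critical point of $\Psi$, and put $\tau=\phi'(N(x))\ge0$. Then
\begin{equation}\label{e:crit}
dl_{\beta_x}=dl_\beta+\tau\,dN\qquad\mbox{at }x.
\end{equation}
We claim that $x\notin m(\F)$. Otherwise $x\in Z_\iota$ and $\beta_x=\beta_\iota$ for some $\iota$. If $\tau>0$, this contradicts the choice of $a$. If $\tau=0$, then $\beta_x=\beta$, which contradicts Lemma~\ref{l:F}. Now write
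$$\Psi=(W+l_{\beta_x})+(l_\beta+\tau N-l_{\beta_x})+(\phi\circ N-\tau N).$$
The first term has a strict local minimum at $x$, by Lemma~\ref{l:W}. The second is convex in the shear coordinates of a lamination containing the support of $\beta_x$, by Lemma~\ref{l:convex}. It is critical at $x$ by (\ref{e:crit}), and so has a minimum there. The third has a minimum at $x$ because $\phi$ is convex. Thus every critical point of $\Psi$ is a strict local minimum.

Courant's mountain pass theorem \cite[Theorem II.1.1]{St} says that a $C^1$ function on Euclidean space which tends to infinity at infinity, and has two strict local minima, has a critical point which is not a local minimum. So $\Psi$ has only one critical point, which must be its unique global minimum. The point $z$ is critical, and $\phi\circ N$ vanishes at $z$ and $z'$. Hence $(W+l_\beta)(z')>(W+l_\beta)(z)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{I:mon}]
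Suppose $q\notin\F$. We have $m\ne m'$ by Proposition~\ref{p:m}. Proposition~\ref{p:min} gives
$$W(m')+l_\beta(m')>W(m)+l_\beta(m),\qquad W(m)+l_{\beta'}(m)\ge W(m')+l_{\beta'}(m').$$
Add these inequalities.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{I:inv} and \ref{I:homeo}]
The difference between the two sides in Theorem~\ref{I:mon} is a sum over the components of $S$. Each of the three conditions in Theorem~\ref{I:inv} makes the corresponding term vanish, so $q=q'$. In particular, $\beta$ is injective on $\QC-\F$. The remaining statements are Theorem~\ref{t:loc} and Proposition~\ref{p:m}.
\end{proof}

For geometrically finite groups, $W$ is, up to a constant, twice the {\em dual volume} of \cite{KrS,Maz}. This gives a variational principle for the volume of the core.

\begin{cor}
Suppose that $G$ is geometrically finite, $q\notin\F$ and $q'\ne q$. In the notation of Theorem~\ref{I:mon},
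$$\Vol C(q)<\Vol C(q')+\tfrac12\bigl(l_\beta(m')-l_{\beta'}(m')\bigr).$$
In particular, if $q$ is quasifuchsian with bending measures $\beta^\pm$, then $\Vol C(q)<\frac12(l_{\beta^+}+l_{\beta^-})(X)$ for every $X\in{\rm Teich}(\Sigma)$.
\end{cor}

\begin{proof}
Along a smooth path in $\QC$, the right derivative of $\Vol C$ is $\frac12l_{\dot\beta}(m)$, by Bonahon's Schl\"afli formula \cite{BonSch}. That of $l_\beta(m)$ is $l_{\dot\beta}(m)+dl_\beta(\dot m)$. So $2\Vol C-l_\beta(m)$ differs from $W\circ m$ by a constant. Apply Proposition~\ref{p:min}, taking $q'$ Fuchsian for the last statement.
\end{proof}

\section{Pleating varieties and planes}\label{s:planes}

\subsection{Pleating varieties}

\begin{proof}[Proof of Theorem~\ref{I:var}]
Let $q\in\P$, and choose a maximal $\lambda$ containing the supports of the $\mu_i$. By (\ref{e:split}), the derivative of $\Im\Gamma_\lambda$ at $q$ is $d\sigma_\lambda\circ A_2$. This is invertible by Theorem~\ref{t:loc}, so $\Im\Gamma_\lambda$ is a real analytic chart near $q$. On $\P$ it equals $\sum a_i\mu_i$. Since $\beta$ is open, every nearby value of $(a_i)$ is attained at a point of $\P$ near $q$. So in this chart $\P$ is an open subset of the span of the $\mu_i$, and the $a_i$ are local analytic coordinates. On $\P$ each $l_{\mu_i}$ is a linear function of $\Re\Gamma_\lambda$, and so is analytic.

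Let $v\ne0$ be tangent to $\P$. Then $A_2(v)=\sum\dot a_it_{\mu_i}$, and (\ref{e:dual}) gives
$$\sum\dot a_i\,\dot l_{\mu_i}=-h(v,v)<0.$$
So the $l_{\mu_i}$ are also local coordinates. Finally, for distinct $q,q'\in\P$, Theorem~\ref{I:mon} reads
$$\sum\bigl(a_i(q)-a_i(q')\bigr)\bigl(l_{\mu_i}(q)-l_{\mu_i}(q')\bigr)<0.$$
Thus both coordinate maps are injective.
\end{proof}

\subsection{Pleating planes}

Let $\mu,\nu$ fill up $\Sigma$. Let $s_*$ be $\pi$ divided by the largest weight of a closed leaf of $\mu$, or $\infty$ if there is no closed leaf. Define $t_*$ from $\nu$ in the same way. We need three known facts.

\begin{enumerate}
\item[(a)] There is a quasifuchsian group $q(s,t)$ with bending measures $(s\mu,t\nu)$, where $s,t>0$, exactly when $s<s_*$ and $t<t_*$ \cite{BO,Lec}.
\item[(b)] As $\epsilon\to0$, the groups $q(\epsilon s,\epsilon t)$ converge to a Fuchsian group \cite{SerS}.
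\item[(c)] Let $(s,t)\to(s_0,t_0)$, where $0<s_0\le s_*$ and $0<t_0\le t_*$ are finite. Then $q(s,t)$ converges to a geometrically finite group whose accidental parabolics are exactly the leaves of weight $\pi$ in $(s_0\mu,t_0\nu)$; see \cite{LecP} and \cite[Theorem B]{Du2}. By continuity of length \cite{Br}, the lengths of these leaves tend to zero, and the lengths of the other components of $\mu$ and $\nu$ have positive limits.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{I:plane}]
By Theorem~\ref{I:var}, the map $L=(l_\mu,l_\nu)$ is an analytic diffeomorphism onto an open set. For $s,t\ge0$ put
$$\kappa(s,t)=\inf\{s\,l_\mu(X)+t\,l_\nu(X):X\in{\rm Teich}(\Sigma)\}.$$
This function is continuous and vanishes on the axes. For $s,t>0$ the infimum is attained, because $l_\mu+l_\nu$ is proper \cite{KerLM}. The set of $(x,y)$ such that $l_\mu(X)\le x$ and $l_\nu(X)\le y$ for some $X$ is closed, and it is convex by Lemma~\ref{l:convex}. Its complement in the open quadrant is $R_{\mu,\nu}$. By separation, a point $(x,y)$ of the open quadrant lies in $R_{\mu,\nu}$ if and only if
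\begin{equation}\label{e:R}
sx+ty<\kappa(s,t)\qquad\mbox{for some }s,t>0.
\end{equation}
Theorem~\ref{I:mon}, applied to $q(s,t)$ and a Fuchsian group, shows that $sl_\mu+tl_\nu<\kappa(s,t)$ at $q(s,t)$. So the image of $L$ lies in $R_{\mu,\nu}$.

\smallskip
Now suppose that $\mu$ and $\nu$ are even, and let $(x,y)\in R_{\mu,\nu}$. We find a preimage by maximizing a function on the rectangle $(0,s_*)\times(0,t_*)$. The form $\vartheta$ vanishes on the connected set $m(\F)$, so we may normalize $W$ to be zero there. Then $W\ge0$ by Proposition~\ref{p:min}. Let $\Phi(s,t)$ be the value of $W(m)+l_\beta(m)$ at $q(s,t)$. Since $dW=-\vartheta$,
$$d\Phi=l_\mu\,ds+l_\nu\,dt .$$
By Proposition~\ref{p:min}, for every $z=(z^+,z^-)\in\T$,
\begin{equation}\label{e:upper}
\Phi(s,t)\le W(z)+s\,l_\mu(z^+)+t\,l_\nu(z^-).
\end{equation}
Put $H=\Phi-sx-ty$. Since $W\ge0$, fact (b) gives $\Phi(\epsilon s,\epsilon t)\ge\epsilon(\kappa(s,t)-o(1))$. So $\sup H>0$ by (\ref{e:R}).

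Taking $z^+=z^-$ in (\ref{e:upper}) gives $H\le\kappa$. Taking $l_\mu(z^+)<x/2$ and $l_\nu(z^-)<y/2$ gives $H\le{\rm const}-(sx+ty)/2$. Hence a maximizing sequence is bounded and stays away from the axes. Let $(s_0,t_0)$ be a limit point of it.

If $s_0=s_*$, then $\mu$ is a union of closed leaves of equal weight. By (c), $\partial H/\partial s=l_\mu-x<-x/2$ near $(s_0,t_0)$. Decreasing $s$ by a small fixed amount then increases $H$ by a fixed amount, which is impossible for a maximizing sequence. So $s_0<s_*$, and likewise $t_0<t_*$. Thus $dH=0$ at $(s_0,t_0)$, that is, $L(q(s_0,t_0))=(x,y)$.

\smallskip
Conversely, suppose that $\mu$, say, is not even. Then $s_*<\infty$. Fix $t<t_*$ and let $s\to s_*$. By (c), $L(q(s,t))$ converges to a point $(x,y)$ with $x,y>0$. By Theorem~\ref{I:mon}, the value of $sl_\mu+tl_\nu$ at $q(s,t)$ is less than its value at $q(s/2,t/2)$. In the limit,
$$s_*x+ty\le(s_*l_\mu+tl_\nu)\bigl(q(s_*/2,t/2)\bigr)<\kappa(s_*,t).$$
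So $(x,y)\in R_{\mu,\nu}$. But $L$ is a homeomorphism onto its image, and $q(s,t)$ has no limit in $\P_{\mu,\nu}$. Hence $(x,y)$ is not in the image.
\end{proof}

\section{Appendix: proof of Lemma~\ref{l:ext}}

We first find an $L^2$ representative of $v$, then make it vanish in the cusps of $\partial C$, and finally correct its boundary values.

\smallskip\noindent{\em An $L^2$ representative.}
We use the visual extension of Ahlfors, Thurston and Reimann; see \cite[Appendix B]{McM}. The vector $v$ is given by a continuous vector field $\xi$ on the sphere such that $\bar\partial\xi$ is bounded and invariant under the group. For $x\in\HH^3$, let $s(x)\in\mathfrak{sl}_2(\CC)$ be the orthogonal projection of $\xi$ to the holomorphic vector fields, for the visual metric at $x$. Then $\omega=ds$ is smooth and closed, descends to $M$, and represents $v$.

The value $\omega(x)$ depends only on $\bar\partial\xi$, linearly, boundedly and equivariantly under the rotations about $x$. The space of Beltrami differentials contains no representation of $SO(3)$ of dimension $1$ or $3$. So $\omega$ is bounded, and $\tr\omega$ and $\ax\omega$ vanish.

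The manifold $M$ is tame \cite{Ag,CG}, and hence analytically tame \cite{Can}. This means that $C$ is exhausted by compact sets whose boundaries have $1$-neighborhoods of uniformly bounded volume. So there are compactly supported Lipschitz functions $\chi_j:C\to[0,1]$, tending to $1$, with $\int_C|d\chi_j|^2$ bounded. Multiply (\ref{e:stokes}) by $\chi_j^2$ and integrate. As $\omega$ is bounded and $\partial C$ has finite area,
$$\|\chi_j\omega\|^2\le{\rm const}\,\bigl(1+\|d\chi_j\|\,\|\chi_j\omega\|\bigr).$$
Therefore $\omega\in L^2(C)$.

\smallskip\noindent{\em The cusps of $\partial C$.}
Take upper half space coordinates $(x_1,x_2,x_3)$, with $z=x_1+ix_2$, in which a given cusp group is generated by $z\mapsto z+1$. For large $T$ we may suppose that $C$ meets the cusp neighborhood $\{x_3\ge T\}$ in $\{0\le x_2\le w\}$, where $0<w\le\infty$. The deformation keeps the generator parabolic, so its class on the cusp group is trivial. Thus $\omega=D\sigma$ in this neighborhood.

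We claim that $\sigma$ is bounded on the face $x_2=0$. At the point $(z_0,x_3)$ write
$$\sigma=\bigl(a_0+a_1(z-z_0)+a_2(z-z_0)^2\bigr)\partial_z.$$
The three basic fields are orthogonal there, with norms comparable to $1/x_3$, $1$ and $x_3$. The horocyclic loop through the point has length $1/x_3$, and $D\sigma$ is bounded. So the holonomy around the loop changes $\sigma$ by $O(1/x_3)$ in norm. This gives $a_2=O(1/x_3)$ and $a_1=O(1)$. Along a vertical ray, the bound on $D\sigma$ gives $\partial a_0/\partial x_3=O(1)$, so $a_0=O(x_3)$. The claim follows.

Hence $\sigma$ is bounded on the part of $C$ where $x_3\ge T$ and $x_2\le x_3$, which has finite volume. Choose $\chi$ supported in this region, with bounded gradient, and equal to $1$ where $x_3\ge2T$ and $x_2\le x_3/2$. Replace $\omega$ by $\omega-D(\chi\sigma)$. After doing this at each cusp, $\omega$ is still in $L^2(C)$ and vanishes far out in the cusps of $\partial C$.

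\smallskip\noindent{\em The boundary values.}
The forms $\omega|_{\partial C}$ and $\eta$ are cohomologous. So $\omega|_{\partial C}-\eta=D\varphi$, with $\varphi$ continuous and smooth on each closed face. In a cusp, $\eta=A$ comes from integrable holomorphic quadratic differentials, and so decays exponentially in $x_3$. Integrating down vertical rays from infinity, we get $A=D\sigma_A$ with $\sigma_A$ decaying exponentially. Far out, $\varphi+\sigma_A$ is a flat section, and hence a constant multiple of $\partial_z$. Thus $\varphi$ and $\nabla\varphi$ are $O(1/x_3)$.

Extend $\varphi$ into the cusp by keeping its components in the frame $x_3\partial/\partial x_j$ independent of $x_2$, and multiplying by a fixed cutoff function of $x_2$ with short support. Then $D\varphi$ is bounded there, and is supported on a set of finite volume. Extend $\varphi$ smoothly over a neighborhood of the remaining compact part of $\partial C$, and cut it off. The form $\omega_0=\omega-D\varphi$ has the required properties. $\square$

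\end{document}
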